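\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator*{\avg}{avg}

\title{A Wiener Test for the Local Times of Gaussian Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which real Gaussian processes with stationary increments have a local time. The variance function defines an increasing sequence of times, which is bounded exactly for differentiable processes. In the unbounded case, a local time exists if and only if a Brownian motion observed at these times is transient, and this is decided by a Wiener test. If the test fails, the occupation measure is almost surely singular. Nothing is assumed about the spectral measure or the paths. The same test decides whether the Gaussian It\^o formula extends to Tanaka's formula.
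\end{abstract}

\section{Introduction}

The Skorokhod-type It\^o formula for a centered Gaussian process $X$ with variance function $V$,
\begin{equation}\label{eq:ito}
\varphi(X_T)=\varphi(X_0)+\int_0^T\varphi'(X_s)\,d^\diamond X_s+\frac12\int_0^T\varphi''(X_s)\,dV(s),
\end{equation}
goes back to Al\`os, Mazet and Nualart \cite{AMN}. Bender \cite{Be} derived it from a mild regularity condition on the Cameron--Martin space and identified the additional terms caused by stochastic discontinuities. For $\varphi=|\cdot-x|$ it should become Tanaka's formula, with a weighted local time as its last term. This leads to a much older question: which Gaussian processes have a local time?

Let $X$ have stationary increments and $X_0=0$. Berman \cite{Ber} proved that a local time exists if
\begin{equation}\label{eq:berman}
\int_0^1 V(t)^{-1/2}\,dt<\infty .
\end{equation}
The condition is not necessary. Differentiable processes violate it and still have a local time \cite{GH73}. On the other hand, some stationary Gaussian processes have none \cite{Li}. For L\'evy processes an exact criterion is classical \cite{Ha}. To our knowledge, none has been available in the Gaussian case, even for stationary processes.

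We give such a criterion here. Put
\begin{equation}\label{eq:tau}
\tau_n=\frac{8^n}{2}\int_0^\infty e^{-2^nt}V(t)\,dt,\qquad n\ge0 .
\end{equation}
This is a smoothed version of the variance of $2^nX_{2^{-n}}$. The sequence is nondecreasing, and it is bounded exactly when $X$ is differentiable in $L^2$. For a finite set $A\subset\R$ define
\[
\frac1{\Cp(A)}=\min_\nu\sum_{s,t\in A}\frac{\nu(s)\nu(t)}{\sqrt{1+|s-t|}},
\]
where $\nu$ runs through the probability measures on $A$, and $\Cp(\emptyset)=0$. Our main result, Theorem \ref{thm:main}, says that \emph{a nondifferentiable $X$ has a local time if and only if}
\begin{equation}\label{eq:wiener}
\sum_{j\ge1}2^{-j/2}\Cp(\T_j)<\infty,\qquad \T_j=\{\tau_n;\ n\ge0\}\cap[2^j,2^{j+1}).
\end{equation}
Equivalently, $|B_{\tau_n}|\to\infty$ almost surely for a Brownian motion $B$.

Three aspects of the result deserve comment.
\begin{itemize}
\item[i)] It applies to every spectral measure, including atomic measures with arbitrary gaps, and the paths may be unbounded on every interval. It is also a dichotomy: if \eqref{eq:wiener} fails, the occupation measure is almost surely purely singular.
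\item[ii)] No criterion in terms of the size of $V$ at the origin can exist. We exhibit two processes with $V_1(t)/V_2(t)\to1$, of which exactly one has a local time. We also exhibit two independent processes with local times whose sum has none.
\item[iii)] If $V$ is absolutely continuous, then \eqref{eq:ito} holds. Tanaka's formula then holds in $L^1$ at almost every level or at almost no level, and the test tells which.
\end{itemize}

The Brownian motion appears because the difference quotients of $X$ at a fixed point behave, from one dyadic scale to the next, like the sequence $(B_{\tau_n})$. Each return of this sequence to zero gives the path a chance to cover the same levels repeatedly. The difficult direction is to show that infinitely many returns force singularity. A plain second moment argument fails, because the returns can cluster. We replace it by one in which the spatial resolution is random and is selected by the difference quotients themselves.

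Section \ref{sec:walk} constructs the random walk of slopes. Section \ref{sec:cone} estimates the time which the graph of $X$ spends in a cone. The main theorem is stated and proved in Section \ref{sec:main}. Section \ref{sec:tanaka} treats Tanaka's formula, Section \ref{sec:ex} contains the examples, and Section \ref{sec:lit} relates the results to earlier work. The appendix proves the Wiener test for Brownian motion along a sequence.

\section{Occupation measures and the slope walk}\label{sec:walk}

Throughout, $(X_t)_{t\in\R}$ is a real, centered, jointly measurable Gaussian process with stationary increments, $X_0=0$, and continuous variance function $V\not\equiv0$. A stationary process is covered by subtracting its value at zero. There is a measure $F$ on $[0,\infty)$, the \emph{spectral measure}, with $\int(1+x^2)^{-1}dF<\infty$ and
\[
V(t)=t^2\int|q_t|^2\,dF,\qquad q_t(x)=\frac{e^{\ii tx}-1}{\ii tx}=e^{\ii tx/2}\,\frac{\sin(tx/2)}{tx/2}.
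\]
We write $q_t=o_t+\ii e_t$, where $o_t(x)=\sin(tx)/(tx)$ and $e_t(x)=(1-\cos tx)/(tx)$.

\begin{defi}
For a bounded interval $I$, let $\mu_I$ be the image of Lebesgue measure on $I$ under $t\mapsto X_t$. The process $X$ \emph{has a local time} if almost surely all $\mu_I$ are absolutely continuous. It is \emph{singular} if almost surely all $\mu_I$ are singular.
\end{defi}

For a measurable function $Y$ with $Y_0=0$, put
\[
D^\delta_\eps(Y)=\eps^{-1}\,\mathrm{Leb}\{u\in[-\delta,\delta];\ |Y_u|\le\eps\}.
\]

\begin{lem}\label{lem:diff}
(i) If $\liminf_{\eps\to0}D_\eps^\delta(X)<\infty$ almost surely for some $\delta>0$, then $X$ has a local time.

(ii) If $\sup_\eps D^1_\eps(X)=\infty$ almost surely, then $X$ is singular.
\end{lem}
\begin{proof}
By stationarity and Fubini's theorem, almost every path has the assumed property at almost every base point $t$. The symmetric density of a finite measure is finite Lebesgue-almost everywhere, and is infinite almost everywhere for its singular part. For (i), apply this to $\mu_I$ with $|I|\le\delta$. For (ii), apply it to $\mu_{I'}$, where $I'$ is the $1$-neighborhood of $I$.
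\end{proof}

Let $\psi_n(x)=(1+4^{-n}x^2)^{-1}$. Then \eqref{eq:tau} reads $\tau_n=\int\psi_n\,dF$, so $\tau_n$ increases to the total mass of $F$. \emph{In the rest of this section and in the next one, $F$ is infinite.} For $n\ge0$ put
\[
\omega_n=\psi_{n+1}-\psi_n,\qquad a_n^2=\tau_{n+1}-\tau_n=\int\omega_n\,dF,\qquad b_n^2=1+a_n^2,
\]
and let $\omega_{-1}=\psi_0$, $a_{-1}^2=\tau_0$. With $y=2^{-n}x$ we have
\[
\omega_n(x)=\frac{3y^2}{(1+y^2)(4+y^2)}\asymp\min(y^2,y^{-2}),\qquad \frac{\omega_{n+1}(x)}{\omega_n(x)}=\frac{4+4y^2}{16+y^2}.
\]
Together with dominated convergence, this gives
\begin{equation}\label{eq:doubling}
\frac{a_{n+1}}{a_n},\ \frac{b_{n+1}}{b_n}\in[\tfrac12,2]\quad(n\ge0),\qquad 2^{-n}a_n\to0 .
\end{equation}
The letters $c,C$ denote positive constants which may change from line to line. They may depend on the parameters $\alpha,p,L$ below. In Sections \ref{sec:walk}--\ref{sec:main} they depend on nothing else, and in particular not on $F$.

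Let $W_i,W_i'$, $i\ge-1$, be independent Gaussian random measures with control measures $\omega_i\,dF$. Since $\sum_i\omega_i=1$, we may assume that
\[
X_t=\sum_{i\ge-1}a_i\int_0^t\xi_i(s)\,ds,\qquad a_i\xi_i(t)=\int\cos(tx)\,W_i(dx)+\int\sin(tx)\,W_i'(dx).
\]
The $\xi_i$ are independent stationary processes of unit variance.

\begin{defi}
Fix $\theta\in\R$. The \emph{slope walk} at $t$ and the shifted difference quotients are
\[
S_k(t)=\theta+\sum_{-1\le i<k}a_i\xi_i(t)\quad(k\ge0),\qquad Q(s,t)=\theta+\frac{X_t-X_s}{t-s}.
\]
\end{defi}

The sequence $(S_k(t))_k$ has the law of $(\theta+B_{\tau_k})_k$. The size of its recent steps is measured by
\[
\Gamma_k(t)=1+\sum_{-1\le i<k}2^{i-k}|\xi_i(t)|.
\]
We omit the argument $t$ when it is zero, and write $Q_u=Q(0,u)$ and $\W_k=\sigma(S_0,\dots,S_k)$. Let $I_n=\{2^{-n-1}<|u|\le2^{-n}\}$, and put $n(u)=n$ for $u\in I_n$. Conditional variances will be bounded from below by
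\[
v(u)^2=\int e_u^2\,dF,\quad w_k(u)^2=\int(1-\psi_k)|q_u|^2\,dF,\quad \sigma(r,u)^2=\int|q_u(x)|^2\sin^2\frac{(r-u)x}2\,F(dx).
\]

\begin{lem}\label{lem:regression}
(i) For $0<|u|\le2^{-k}$ we have $|E[Q_u|\W_k]-S_k|\le Ca_k\Gamma_k$ and
\[
\max\{v(u),w_k(u)\}^2\le\Var(Q_u|\W_k)\le E[(Q_u-S_k)^2]\le Ca_k^2+w_k(u)^2 .
\]
If $u\in I_k$, then $w_k(u)\le C_0a_k$ for an absolute constant $C_0$.

(ii) For $r\in I_n$ and $u\ne0$ we have $\Var(Q_u|\W_n,Q_r)\ge c\,\sigma(r,u)^2$.
\end{lem}
\begin{proof}
(i) Let $y=2^{-k}x$. For $i<k$, the Cauchy--Schwarz inequality gives
\[
E[(Q_u-S_k)\xi_i]^2\le\int(1-o_u)^2\omega_i\,dF\le C4^{i-k}a_k^2,
\]
because $|1-o_u|\le2\min(1,y^2)$ and $\omega_i\le4^{i+1}x^{-2}$. This proves the first claim. The lower variance bounds hold because $\W_k$ is independent of all $W'_i$ and of the $W_i$ with $i\ge k$. Next,
\[
E[(Q_u-S_k)^2]=\int\psi_k|q_u-1|^2\,dF+w_k(u)^2,
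\]
and $|q_u-1|\le2\min(1,y)$. For $u\in I_k$ we also have $|q_u|\le\min(1,4/y)$, which gives the last claim.

(ii) Given the $W_i$ with $i<n$, the variance of $Q_u-\beta Q_r$, $\beta\in\R$, is $\int J\,dF$, where
\[
J=(e_u-\beta e_r)^2+(1-\psi_n)(o_u-\beta o_r)^2 .
\]
Since $e_r^2=|q_r|^2\sin^2(rx/2)\le C|q_r|^2(1-\psi_n)$, the Cauchy--Schwarz inequality yields
\[
|q_u|^2|q_r|^2\sin^2\frac{(r-u)x}2=\bigl((e_u-\beta e_r)o_r-(o_u-\beta o_r)e_r\bigr)^2\le C|q_r|^2J .
\]
Divide by $|q_r|^2$. If $q_r(x)=0$, then $x\ge2^n$, and $J\ge|q_u|^2/2$ directly.
\end{proof}

The quantities $v,w_k,\sigma$ can be very small when the lags are close to periods of $X$. The next lemma shows that such lags are rare. The symbol $\avg$ denotes the normalized Lebesgue integral.

\begin{lem}\label{lem:avg}
For $0\le n\le m$,
\[
\avg_{u\in I_m}\Bigl(\frac{a_m}{w_m(u)}\Bigr)^{3/4}+\avg_{u\in I_m}\Bigl(\frac{a_m}{v(u)}\Bigr)^{1/4}+\avg_{r\in I_n,\,u\in I_m}\Bigl(\frac{a_m}{\sigma(r,u)}\Bigr)^{1/2}\le C .
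\]
\end{lem}
\begin{proof}
For $x>0$, $0<\gamma<1$ and any interval $I$,
\begin{equation}\label{eq:sine}
\avg_{u\in I}|\sin(ux/2)|^{-\gamma}\le C_\gamma\min(1,|I|x)^{-\gamma}.
\end{equation}
Let $\Pi$ be the probability measure $a_m^{-2}\omega_m\,dF$, and put $s_u=|\sin(ux/2)|/\min(1,2^{-m}x)$. Then $w_m(u)^2$, $v(u)^2$ and $\sigma(r,u)^2$ are at least $ca_m^2$ times the $\Pi$-integrals of $s_u^2$, $s_u^4$ and $s_u^2s_{r-u}^2$, respectively. Move the negative powers inside the $\Pi$-integrals by Jensen's inequality and apply \eqref{eq:sine}. In the third term, integrate over $r$ first.
\end{proof}

In particular, there is an absolute $c_0\in(0,1)$ such that $v(u)\ge c_0a_n$ on at least half of $I_n$, for every $n$.

We finally record two consequences of the Cameron--Martin formula. Let $h$ belong to the Gaussian space spanned by the $W_i,W'_i$, and let $\Phi\ge0$ be a function of countably many elements of this space. Write $\Phi^h$ for the variable obtained by replacing each such element $G$ by $G+E[Gh]$. Then $E[\Phi^h]=E[\Phi\, e^{h-E[h^2]/2}]$, see \cite[Theorem 14.1]{Ja}. Since $\cosh\ge1$, we get, for $d\le2$ and directions $h_1,\dots,h_d$ whose $L^2$-norms are bounded by an absolute constant,
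\begin{equation}\label{eq:upper}
E[\Phi]\le C\,E\int_{[-1,1]^d}\Phi^{z_1h_1+\dots+z_dh_d}\,dz .
\end{equation}
Since $E[\Phi]=E[\Phi^{zh}e^{-zh-z^2E[h^2]/2}]$, we also get, for $E[h^2]\le1$,
\begin{equation}\label{eq:lower}
E[\Phi]\ge c\,E\Bigl[\1_{\{|h|\le1\}}\int_{-5}^5\Phi^{zh}\,dz\Bigr].
\end{equation}

\section{The time spent in a cone}\label{sec:cone}

In this section we compare the integral $\int\1_{\{|Q_u|\le L\}}\,du/|u|$ with an additive functional of the slope walk. Define
\[
\kappa_k(r)=a_k^2\,(b_k^2+r^2)^{-3/2}.
\]
Then
\begin{equation}\label{eq:kappa}
\kappa_k\le1,\qquad|\kappa_k'|\le3b_k^{-2},\qquad\kappa_k(r+d)\le(1+|d|/b_k)^3\kappa_k(r).
\end{equation}
Fix an integer $n_0\ge0$ and a number $M\ge1$. For $k\ge n_0$ put
\[
g_k(t)=\exp\Bigl(-\frac1M\sum_{n_0\le i<k}\kappa_i(S_i(t))\Bigr).
\]
This is the probability that the point $t$ survives until scale $k$ when it is killed at rate $\kappa_i(S_i(t))/M$. For $\alpha>0$,
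\begin{equation}\label{eq:telescope}
g_k^\alpha\,\kappa_k(S_k)\asymp M(g_k^\alpha-g_{k+1}^\alpha),\qquad\text{and hence}\qquad\sum_{k\ge n_0}g_k^\alpha\,\kappa_k(S_k)\le CM .
\end{equation}
This bound is deterministic. The first two lemmas show that the sum is dominated neither by large steps of the walk nor by positions far from zero.

\begin{lem}\label{lem:gamma}
For $\alpha>0$ and $p\ge1$ we have $E\sum_{k\ge n_0}g_k^\alpha\,\kappa_k(S_k)\,\Gamma_k^p\le CM$.
\end{lem}
\begin{proof}
By \eqref{eq:doubling} and \eqref{eq:kappa}, $\kappa_{i+1}(S_{i+1})\le32(1+|\xi_i|)^3\kappa_i(S_i)$. Hence, if $k-l\ge n_0$,
\[
E[g_k^\alpha\kappa_k(S_k)|\xi_{k-l}|^p]\le C\,C_1^l\,E[g_{k-l}^\alpha\kappa_{k-l}(S_{k-l})],
\]
where $C_1$ does not depend on $p$. For each of the at most $l$ remaining values of $k$, the left-hand side is at most $C$. H\"older's inequality gives $\Gamma_k^p\le C(1+\sum_{l\ge1}2^{-pl/2}|\xi_{k-l}|^p)$. The claim now follows from \eqref{eq:telescope} if $2^{p/2}>C_1$. It follows for smaller $p$ because $\Gamma_k\ge1$.
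\end{proof}

\begin{lem}\label{lem:lyapunov}
There is an absolute constant $K$ such that, for every nonincreasing $(\W_k)$-adapted sequence $(\lambda_k)$ with values in $[0,1]$,
\[
E\sum_{k\ge n_0}\lambda_k\kappa_k(S_k)\le C+C\,E\sum_{k\ge n_0}\lambda_k\kappa_k(S_k)\1_{\{|S_k|\le Kb_k\}} .
\]
\end{lem}
\begin{proof}
Let $\Psi_k(r)=(b_k^2/4+r^2)^{-1/2}$ and $d_k(r)=E[\Psi_{k+1}(r+a_k\xi_k)]-\Psi_k(r)$. By Taylor's formula,
\[
d_k(r)=\Psi_{k+1}(r)-\Psi_k(r)+a_k^2\,E\Bigl[\xi_k^2\int_0^1(1-z)\Psi_{k+1}''(r+za_k\xi_k)\,dz\Bigr].
\]
Since $|b_{k+1}^2-b_k^2|\le3a_k^2$ and $|\Psi_{k+1}''|\le Cb_k^{-3}$, we have $|d_k|\le Ca_k^2b_k^{-3}$. Moreover, $\Psi_{k+1}(r)-\Psi_k(r)\ge-\frac38a_k^2|r|^{-3}$. As $|r|/b_k\to\infty$, we have $\Psi''_{k+1}(r)\sim2|r|^{-3}$, and the event $|a_k\xi_k|>|r|/2$ has probability at most $e^{-r^2/(8b_k^2)}$. So the expectation in the display is $(1+o(1))|r|^{-3}$, uniformly in $k$ and $F$. For a suitable $K$ we obtain
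\[
\kappa_k(r)\le2d_k(r)+C\kappa_k(r)\1_{\{|r|\le Kb_k\}} .
\]
Finally, $0\le\Psi_k\le2$, so summation by parts shows that
\[
E\sum_{k=n_0}^N\lambda_kd_k(S_k)=E\sum_{k=n_0}^N\lambda_k\bigl(\Psi_{k+1}(S_{k+1})-\Psi_k(S_k)\bigr)\le2 .\qedhere
\]
\end{proof}

At scales with $a_k<1$ the path is nearly linear, and there we must keep its slope away from zero. For $R>0$ and $m\le\infty$ consider the events
\[
\G_m^R(t)=\bigl\{|S_k(t)|+a_k\Gamma_k(t)\ge R\ \text{ for all }k\text{ with }n_0\le k\le m\text{ and }a_k<1\bigr\}.
\]
Define the symmetric set of \emph{regular lags}
\[
\Rg=\bigcup_{n\ge n_0:\ a_n\ge1}\{u\in I_n;\ v(u)\ge c_0a_n\}.
\]
Put $\chi^R_u=1$ if $u\in\Rg$, and let $\chi^R_u$ be the indicator of $\G^R_{n(u)}(0)$ otherwise.

\begin{prop}\label{prop:one}
For $\alpha>0$, $L\ge1$ and $R\ge2L+1$,
\[
\int_{|u|\le2^{-n_0}}E\bigl[\chi_u^R\,g_{n(u)}^\alpha\1_{\{|Q_u|\le L\}}\bigr]\frac{du}{|u|}\le CM .
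\]
\end{prop}
\begin{proof}
We assign to almost every $u\in I_m$ an integer $l\ge0$, and condition at the scale $k=m-l$. For $u\in\Rg$ let $l=0$. Otherwise define $l$ by
\[
4^{-l-1}<\frac{w_m(u)}{C_0a_m}\le4^{-l}.
\]
By Lemma \ref{lem:avg}, the lags with a given $l$ fill a proportion at most $C2^{-3l/2}$ of $I_m$. In particular, those with $k<n_0$ contribute at most $C$ to the integral. Assume $k\ge n_0$. We claim that
\begin{equation}\label{eq:sd}
c\,2^{-l}a_k\le\Var(Q_u|\W_k)^{1/2}\le Ca_k .
\end{equation}
For $u\in\Rg$ this is Lemma \ref{lem:regression}. For other $u$, the inequality $1-\psi_k\le4^l(1-\psi_m)$ and \eqref{eq:doubling} give
\[
w_m(u)\le w_k(u)\le2^lw_m(u)\le C2^{-l}a_m\le Ca_k .
\]
Further, $\omega_k\le C(1-\psi_k)|q_u|^2$ on $[0,2^m]$ and $\omega_k\le C4^{-l}\omega_m$ on $(2^m,\infty)$. Hence $a_k\le C2^{-l}a_m\le C2^lw_m(u)$, and \eqref{eq:sd} follows from Lemma \ref{lem:regression}.

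Next we show that, whenever $a_k\ge1$ or $|S_k|+a_k\Gamma_k\ge R$,
\begin{equation}\label{eq:cond}
P(|Q_u|\le L\,|\,\W_k)\le C2^l\kappa_k(S_k)\Gamma_k^3 .
\end{equation}
Recall that the conditional mean is within $Ca_k\Gamma_k$ of $S_k$. If $a_k\ge1$, then \eqref{eq:sd} bounds the conditional density on $[-L,L]$ by $C2^la_k^{-1}\Gamma_k^3(1+|S_k|/a_k)^{-3}$. If $a_k<1$ and $|S_k|\ge2L$, then Markov's inequality bounds the probability by $Ca_k^3\Gamma_k^3|S_k|^{-3}$. If $a_k<1$ and $|S_k|<2L$, then $a_k\Gamma_k\ge1$, so that $\kappa_k(S_k)\Gamma_k^2\ge c$. This proves \eqref{eq:cond}.

The condition preceding \eqref{eq:cond} is $\W_k$-measurable and holds when $\chi_u^R=1$. Also $g_m\le g_k$. The integral is therefore at most
\[
C+C\sum_{l\ge0}2^{-l/2}\sum_{k\ge n_0}E[g_k^\alpha\kappa_k(S_k)\Gamma_k^3],
\]
and Lemma \ref{lem:gamma} applies.
\end{proof}

\begin{prop}\label{prop:two}
For $L\ge1$ there is a number $R(L)$ with the following property. Let $\alpha>0$, $R\ge R(L)$ and, with $n=n(r)$ and $m=n(u)$,
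\[
\Xi(r,u)=E\bigl[e^{-|S_n|/a_n}\,\chi^R_u\,g_m^\alpha\,\1_{\{|Q_r|\le L,\ |Q_u|\le L\}}\bigr].
\]
Then
\[
\int_{\Rg}\int_{|u|\le|r|}\Xi(r,u)\,\frac{du}{|u|}\frac{dr}{|r|}\le CM^2 .
\]
\end{prop}
\begin{proof}
Let $r\in\Rg\cap I_n$, and note that $a_n^{-1}e^{-|S_n|/a_n}\le C\kappa_n(S_n)$. Let $j\ge n$ be the first index with $2^{-j}a_j\le c_12^{-n}a_n$. It exists by \eqref{eq:doubling}. For a small absolute constant $c_1$,
\[
\int_{(2^j,\infty)}e_r^2\,dF\le C4^{n-j}a_j^2\le\tfrac12v(r)^2 .
\]
Put $m^*=j+\lceil\log_2b_j\rceil$, which depends only on $n$.

\emph{Scales $m\ge m^*$.} Let $h$ be $\sum_i\int_{[0,2^j]}e_r\,dW'_i$, normalized to unit variance. A shift in direction $h$ leaves all $\xi_i(0)$ unchanged. Moreover,
\[
E[Q_rh]\ge ca_n,\qquad|E[Q_uh]|\le\Bigl(\int_{[0,2^j]}e_u^2\,dF\Bigr)^{1/2}\le C_22^{j-m}a_j\le C_2,
\]
with an absolute $C_2$. Thus \eqref{eq:upper} gives
\[
\Xi(r,u)\le C\,E\bigl[\kappa_n(S_n)g_n^{\alpha/2}\cdot\chi^R_u\,g_m^{\alpha/2}\1_{\{|Q_u|\le L+C_2\}}\bigr].
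\]
Sum over $n$ by \eqref{eq:telescope}, and then apply Proposition \ref{prop:one}. With $R(L)=2(L+C_2)+1$, these scales contribute at most $CM^2$.

\emph{Scales $n\le m<m^*$.} Use $g_m\le g_n$ and condition on $\W_n$. By Lemma \ref{lem:regression},
\[
\Xi(r,u)\le C\,E[\kappa_n(S_n)g_n^\alpha]\,\min\{1,\sigma(r,u)^{-1}\}.
\]
By Lemma \ref{lem:avg}, the average of the last factor over $I_n\times I_m$ is at most $Cb_m^{-1/2}$. We have $b_m\ge c_12^{m-n}$ for $n\le m<j$, and $b_m\ge2^{j-m}b_j\ge2^{m^*-m-1}$ for $j\le m<m^*$. Hence $\sum_{n\le m<m^*}b_m^{-1/2}\le C$. By \eqref{eq:telescope}, these scales contribute at most $CM$.
\end{proof}

\section{The Wiener test}\label{sec:main}

We now have the tools for the main result.

\begin{thm}\label{thm:main}
Let $X$ be a Gaussian process with stationary increments as in Section \ref{sec:walk}. If $(\tau_n)$ is bounded, then $X$ has a local time. If $(\tau_n)$ is unbounded, the following are equivalent:
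\begin{itemize}
\item[(a)] $X$ has a local time;
\item[(b)] the series \eqref{eq:wiener} converges;
\item[(c)] $|B_{\tau_n}|\to\infty$ almost surely, where $B$ is a Brownian motion;
\item[(d)] $\int_0^1\1_{\{|X_t|\le t\}}\,dt/t<\infty$ almost surely.
\end{itemize}
If these conditions fail, then $X$ is singular.
\end{thm}

The hard part is contained in the next proposition. We deduce the theorem from it first.

\begin{prop}\label{prop:main}
There is an absolute constant $c>0$ with the following property. Suppose that $F$ is infinite and (c) fails. Then, for every $f\in C^1(\R)$ with $f(0)=0$,
\[
P\Bigl(\sup_\eps D^1_\eps(X+f)=\infty\Bigr)\ge c .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $F$ is finite, then $X$ has an absolutely continuous version whose derivative is nonzero almost everywhere. The area formula provides a local time, as in \cite{GH73}. Now let $F$ be infinite and take $\theta=0$. Proposition \ref{prop:bm} shows that (b) and (c) are equivalent.

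(c) $\Rightarrow$ (d). The series $\sum_k\kappa_k(S_k)\1_{\{|S_k|\le Kb_k\}}$ converges almost surely. Indeed, only finitely many of its terms with $a_k<1$ are nonzero. Each term with $a_k\ge1$ is at most $C\,P(|S_{k+1}|\le1\,|\,\W_k)$, and these probabilities are summable by L\'evy's conditional Borel--Cantelli lemma. Apply Lemma \ref{lem:lyapunov}, with $\lambda_k$ the indicator that the sum of the terms before $k$ is at most $N$. Letting $N\to\infty$, we find $\sum_k\kappa_k(S_k)<\infty$ almost surely. Thus $\inf_kg_k>0$. By Proposition \ref{prop:one} with $L=M=1$, the integral in (d) is finite almost surely on $\G_\infty^3(0)$. The probability of this event tends to one as $n_0\to\infty$.

(d) $\Rightarrow$ (a). Let $h=S_0/\tau_0$ and $\underline h(u)=E[X_uh]$. The function $\underline h$ is $C^1$, with $|\underline h'|\le1=\underline h'(0)$. Choose $\delta\le1$ such that $|\underline h(u)|\ge|u|/2$ for $|u|\le\delta$. Treating $|u|\le2\eps$ and $|u|>2\eps$ separately, we obtain
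\[
\int_{-1/2}^{1/2}D^\delta_\eps(X+z\underline h)\,dz\le4+4\int_{-\delta}^\delta\1_{\{|X_u|\le|u|\}}\frac{du}{|u|}.
\]
The right-hand side is finite by (d) and time reversal. By Fatou's lemma and Fubini's theorem, there is a $z$ such that $\liminf_{\eps\to0} D^\delta_\eps(X+z\underline h)<\infty$ almost surely. The laws of $X+z\underline h$ and $X$ are equivalent, so Lemma \ref{lem:diff}(i) applies.

Finally, suppose that (c) fails. Write $X=X'+X''$, where $X'$ carries the frequencies in $[0,N]$ and $X''$ carries the others. The two parts are independent, and $X'$ has smooth paths. The slope walk of $X'$ converges, so (c) also fails for $X''$. By Proposition \ref{prop:main}, the event $\{\sup_\eps D_\eps^1(X)=\infty\}$ has conditional probability at least $c$, given the restrictions of all $W_i,W_i'$ to $[0,N]$. Let $N\to\infty$. By L\'evy's zero-one law the event has probability one, and $X$ is singular by Lemma \ref{lem:diff}(ii).
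\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Put $Y=X+f$ and $\theta=f'(0)$. By Proposition \ref{prop:bm},
\begin{equation}\label{eq:rec}
\liminf_k|S_k|=0\quad\text{almost surely.}
\end{equation}

\emph{Step 1: a reduction.} Let $\ell=\liminf_k(|S_k|+a_k\Gamma_k)$. Since $2^{-k}a_k\to0$, this is a tail variable of the Brownian motion which drives $(S_k)$. So $\ell$ is almost surely a constant in $[0,\infty]$.

Suppose $\ell=0$, and let $\eta>0$. Choose $N$ with $|f'-\theta|\le\eta$ on $[-2^{-N},2^{-N}]$, and stop at the first $k\ge N$ with $|S_k|+a_k\Gamma_k\le\eta$. By Lemma \ref{lem:regression}, the average of $|Y_u/u|$ over $I_k$ has expectation at most $C\eta$. With probability at least $1/2$, we therefore have $|Y_u|\le4C\eta2^{-k}$ on half of $I_k$, and then $\sup_\eps D^1_\eps(Y)\ge c/\eta$. Letting $\eta\to0$ proves the proposition in this case.

Now suppose $\ell>0$. Multiplying $Y$ by a positive constant multiplies $S_k$, $a_k$ and $\ell$ by this constant, and affects neither \eqref{eq:rec} nor the assertion. We may thus assume that $\ell>R'$, where $R'\ge2$ is an absolute constant specified below. We claim that
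\begin{equation}\label{eq:div}
\sum_k\kappa_k(S_k)=\infty\quad\text{almost surely.}
\end{equation}
On the event that this series converges, $\sum_k\kappa_k(S_k)\Gamma_k^2$ converges too, by Lemma \ref{lem:gamma}. For large $k$, the inequalities $|S_k|\le1$ and $a_k<2$ imply $a_k\Gamma_k\ge1$, and so $\kappa_k(S_k)\Gamma_k^2\ge c$. They hold only finitely often. If $a_k\ge2$, then $P(|S_k|\le1\,|\,\W_{k-1})\le C\kappa_{k-1}(S_{k-1})$. By the conditional Borel--Cantelli lemma, $|S_k|\le1$ holds only finitely often along these indices as well. In view of \eqref{eq:rec}, the event is null.

\emph{Step 2: the test variable.} The absolute constants $R$, $R'\ge R+10$ and $\eta\in(0,1/2)$ are fixed below, in this order. Choose $k_0$ with $\tau_{k_0}\ge1/\eta$, and put
\[
h_0=\frac{S_{k_0}-\theta}{\tau_{k_0}},\qquad\rho(t)=\frac1{\tau_{k_0}}\int\cos(tx)\psi_{k_0}(x)\,F(dx).
\]
Then $E[h_0^2]\le\eta$. The shift by $h_0$ adds $\rho(t)$ to $S_k(t)$ for $k\ge k_0$, and adds $\int_0^t\rho$ to $X_t$. Choose $n_0\ge k_0$ so large that
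\[
|f'-\theta|\le1\ \text{ and }\ 1-\eta\le\rho\le1\ \text{ on }[0,2^{-n_0}],\qquad P(\G_\infty^{R'}(0))\ge1-\eta .
\]
Let $\Rg_+=\Rg\cap(0,\infty)$. For $t\in\Rg_+$, $n=n(t)$ and $k\ge n_0$ set
\[
U(t)=e^{-(|S_n(0)|+|S_n(t)|)/a_n},\qquad H^R(t)=\1_{\G^R_\infty(0)\cap\G_\infty^R(t)},\qquad\phi_k(y)=2^k\1_{\{|y|\le2^{-k}\}} .
\]
With $\pi_k=g_k(0)-g_{k+1}(0)$, define
\[
Z_k=\int_{\{t\in\Rg_+;\ n(t)\le k\}}U(t)H^R(t)\,g_k(t)\,\phi_k(Y_t)\,dt,\qquad Z=\sum_{k=n_0}^N\pi_kZ_k .
\]
So the scale at which the origin is killed selects the resolution, and only the points alive at this scale are counted. The variable $Z$ is bounded, and $Z\le\sup_\eps D_\eps^1(Y)$. We shall prove that, for all large $M$ and then for large $N$,
\begin{equation}\label{eq:moments}
E[Z^2]\le2E[Z]+CM^2,\qquad E[Z]\ge cM .
\end{equation}
The Paley--Zygmund inequality then gives $P(Z\ge cM)\ge c$, and $M\to\infty$ completes the proof.

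\emph{Step 3: the second moment.} As $\sum_k\pi_k\le1$, we have $Z^2\le\sum_k\pi_kZ_k^2$. Write $Z_k^2$ as twice an integral over $t<s$ in $\Rg_+$. We describe the triple $\{0,t,s\}$ as $\{t_0,t_0+r,t_0+u\}$, where
\[
(t_0,r,u)=(0,s,t)\ \text{ if }t\le s/2,\qquad(t_0,r,u)=(t,-t,s-t)\ \text{ if }t>s/2 .
\]
In both cases $r\in\Rg$ and $u=\min(t,s-t)\le|r|$. Let $n=n(r)$ and $m=n(u)$.

Terms with $k<m$ occur only in the second case, and there $s-t\le2^{-k}$. Integrating over $s$ shows that they contribute at most $2E[Z]$. For fixed $(s,t)$, the sum of the other terms is at most
\begin{equation}\label{eq:Phi}
\Phi=e^{-|S_n(t_0)|/a_n}\1_{\G_m^R(t_0)}\,g_m(t_0)^{1/2}\sum_{k\ge m}\frac{\kappa_k(S_k(0))\,g_k(0)^{1/2}}M\,\phi_k(Y_s)\phi_k(Y_t).
\end{equation}
We shall estimate $E[\Phi]$ by \eqref{eq:upper}, using $h_0$ and a second direction $h_1$.

Let $G=Q(0,t)-Q(t,s)$. Its variance is $\Delta^2=\int|\gamma|^2dF$, where $\gamma=q_t-e^{\ii tx}q_{s-t}$. With $\lambda=t/s$ and $\zeta=1-\lambda+\lambda e^{\ii sx}$,
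\[
|\gamma|=\frac{|e^{\ii tx}-\zeta|}{sx\,\lambda(1-\lambda)}\ge\frac{1-|\zeta|^2}{2sx\,\lambda(1-\lambda)}=e_s(x).
\]
Since $s\in\Rg$ and $|n-n(s)|\le1$, it follows that $\Delta\ge v(s)\ge ca_n\ge c$. Put $h_1=G/\Delta^2$, so that $E[h_1^2]\le C$.

We need the effect of $h_1$ on the slope walks. For $x\le2^m$ we have
\[
|\gamma|^2=(o_t-o_{s-t})^2+(e_t+e_{s-t})^2\ge c\min(1,s^2x^2).
\]
To see this, use the second square if $(s-u)x\le3$. Otherwise use the first square and $ux\le1$. For $t'\in[0,s]$, the number $\mathrm{Re}(e^{-\ii t'x}\gamma)$ is the difference of two averages of $\cos(x(\cdot-t'))$ over subintervals of $[0,s]$. Its modulus is thus at most $2\min(1,s^2x^2)$. Now split
\[
E[S_i(t')G]=\int\psi_i\,\mathrm{Re}(e^{-\ii t'x}\gamma)\,dF
\]
at $x=2^m$. The lower part is at most $C\Delta^2$ in modulus. For $i\le m$, the upper part is at most $C\Delta a_i$, by the Cauchy--Schwarz inequality and $\psi_i\le C\omega_i$ on $[2^i,\infty)$. For $i>m$ we use in addition $\sqrt{\tau_i-\tau_m}\le C2^{i-m}a_i$ and $b_m\le2^{i-m}b_i$. We obtain
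\begin{equation}\label{eq:effect}
|E[S_i(t')h_1]|\le\begin{cases}C(1+a_i/\Delta)\le Cb_i,&i\le m,\\ C2^{i-m}b_i,&i>m.\end{cases}
\end{equation}

Let a superscript $z=(z_0,z_1)$ denote the shift by $z_0h_0+z_1h_1$. It adds a vector $Az$ to the pair $(Q(t_0,t_0+r),Q(t_0,t_0+u))$. Both entries in the first column of $A$ lie in $[1-\eta,1]$. The entries in the second column differ by a number of modulus in $[1/2,1]$, because the two quotients differ by $\pm G$ or $\pm(1-\lambda)G$, the latter when $\lambda\le1/2$. The first of these entries is bounded by $C$, by \eqref{eq:effect} with $i=n$, Lemma \ref{lem:regression} and $\Delta\ge ca_n$. Hence $A$ and $A^{-1}$ are bounded by absolute constants if $\eta$ is small.

Let $z^*\in\R^2$ be the random point at which $Y_s^z=Y_t^z=0$. The set
\[
\Omega_k=\{z\in[-1,1]^2;\ |Y_s^z|\le2^{-k},\ |Y_t^z|\le2^{-k}\}
\]
has area at most $C2^{n+m-2k}$, and lies within distance $C2^{m-k}$ of $z^*$. By \eqref{eq:effect}, for $k\ge m$ and $z\in\Omega_k$,
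\[
|S_i^z(0)-S_i^{z^*}(0)|\le Cb_i,\qquad n_0\le i\le k .
\]
Therefore \eqref{eq:kappa} and \eqref{eq:telescope}, applied to the walk $S^{z^*}(0)$, give
\[
\sum_{k\ge m}\frac{4^k}M\int_{\Omega_k}\kappa_k(S^z_k(0))\,g^z_k(0)^{1/2}dz\le\frac{C2^{n+m}}M\sum_{k\ge m}\kappa_k(S_k^{z^*}(0))\,g_k^{z^*}(0)^{c}\le C2^{n+m}.
\]
The left-hand side vanishes unless $\Omega_m\ne\emptyset$. In that case $|Q(t_0,t_0+r)|$ and $|Q(t_0,t_0+u)|$ are at most an absolute constant $L$.

It remains to treat the factors in front of the sum in \eqref{eq:Phi}. A shift with $z\in[-1,1]^2$ changes $S_i(t_0)$ by at most $Cb_i$ for $n_0\le i\le m$, and changes $\Gamma_i(t_0)$ by at most $C$. The product of the shifted factors is therefore at most
\[
Ce^{-|S_n(t_0)|/a_n}\1_{\G_m^{R-C_3}(t_0)}\,g_m(t_0)^\alpha,
\]
with absolute constants $\alpha,C_3>0$. We fix $R=R(L)+C_3$. Then \eqref{eq:upper} and stationarity yield $E[\Phi]\le C\,\Xi(r,u)/|ru|$, with $\Xi$ formed with the parameters $\alpha,L,R(L)$. Proposition \ref{prop:two} proves the first inequality in \eqref{eq:moments}.

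\emph{Step 4: the first moment.} By monotone convergence we may take $N=\infty$. Fix $t\in\Rg_+$, let $n=n(t)$, and put $\hat g_k=g_k(0)g_k(t)$. The reflection $\xi_i\mapsto\xi_i(t-\cdot)$ preserves the joint law, fixes $Y_t$, and exchanges the walks at $0$ and $t$. Since
\[
\hat g_k-\hat g_{k+1}\le(g_k-g_{k+1})(0)\,g_k(t)+(g_k-g_{k+1})(t)\,g_k(0),
\]
we find
\[
2E[Z]\ge\int_{\Rg_+}E\Bigl[U(t)H^R(t)\sum_{k\ge n}(\hat g_k-\hat g_{k+1})\phi_k(Y_t)\Bigr]dt .
\]
Apply \eqref{eq:lower} with $h=h_0$. For $|z|\le5$, the shifted value of $UH^R$ is at least $cUH^{R'}$. By \eqref{eq:kappa} and \eqref{eq:telescope}, the shifted value of $\hat g_k-\hat g_{k+1}$ is at least $c(\hat g_k^\beta-\hat g_{k+1}^\beta)$, with $\beta=6^3$. If $|Q_t|\le1$, then the shifted $Y_t$ vanishes for some $|z|\le4$. So the integral of the shifted $\phi_k(Y_t)$ over $[-5,5]$ is at least $2^n$, for all $k\ge n$. The sum over $k$ telescopes, and $\hat g_k\to0$ by \eqref{eq:div}. Hence
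\[
E[Z]\ge c\int_{\Rg_+}E\bigl[U(t)\,\hat g_n^\beta\,\1_{\{|Q_t|\le1\}}\,H^{R'}(t)\1_{\{|h_0|\le1\}}\bigr]\frac{dt}t .
\]
To remove the last two factors, put
\[
T_1=\int_{\Rg_+}U(t)\,\hat g_n^\beta\,\1_{\{|Q_t|\le1\}}\frac{dt}t .
\]
Proposition \ref{prop:two} gives $E[T_1^2]\le CM^2$, because $\chi_u^R=1$ on $\Rg$. By reflection, the failure of $\G^{R'}_\infty(t)$ costs the same as the failure of $\G^{R'}_\infty(0)$. The latter failure and the event $\{|h_0|>1\}$ have probability at most $\eta$ each. By the Cauchy--Schwarz inequality,
\[
E[Z]\ge c\bigl(E[T_1]-CM\sqrt\eta\bigr).
\]
It remains to show $E[T_1]\ge cM$, with $c$ independent of the small number $\eta$.

\emph{Step 5: a lower bound for $E[T_1]$.} Write $S_i(0)=\bar S_i+\tilde S_i$ and $S_i(t)=\bar S_i-\tilde S_i$. The reflection changes the sign of $\tilde S$ and fixes $(\bar S,Q_t)$. These Gaussian families are therefore independent. For $i\le n$, splitting the integral at $2^i$ and $2^n$ gives
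\[
E[\tilde S_i^2]\le\int\psi_i(x)\min(1,4^{-n}x^2)\,F(dx)\le C4^{i-n}\sum_{j=i}^na_j^2 .
\]
Since $a_i\ge2^{i-j}a_j$ for $i\le j$,
\[
\sum_{n_0\le i<n}\frac{\|\tilde S_i\|_2}{b_i^2}\le C\sum_{j\le n}2^{j-n}\sum_{i\le j}\frac{2^{i-j}a_j}{1+4^{i-j}a_j^2}\le C .
\]
Consequently each exponential moment of $\Theta=|\tilde S_n|/a_n+\sum_{n_0\le i<n}|\tilde S_i|/b_i^2$ is bounded by an absolute constant. For a sequence $y=(y_i)$ let
\[
\Lambda(y)=\exp\Bigl(-\frac{|y_n|}{a_n}-\frac\beta M\sum_{n_0\le i<n}\kappa_i(y_i)\Bigr).
\]
Then $U(t)\hat g_n^\beta=\Lambda(\bar S+\tilde S)\Lambda(\bar S-\tilde S)$. By \eqref{eq:kappa}, $|\log\Lambda(\bar S\pm\tilde S)-\log\Lambda(\bar S)|\le C\Theta$. Using the independence twice, we get
\[
E[U(t)\hat g_n^\beta\1_{\{|Q_t|\le1\}}]\ge c\,E[\Lambda(\bar S)^2\1_{\{|Q_t|\le1\}}]\ge c\,E[e^{-2|S_n|/a_n}g_n^{2\beta}\1_{\{|Q_t|\le1\}}].
\]
Only the walk at the origin is left. Let $K'\ge1$. By Lemma \ref{lem:regression}, $P(|Q_t|\le1\,|\,\W_n)\ge c(K')/a_n$ on $\{|S_n|\le Kb_n,\ \Gamma_n\le K'\}$. As $\Rg$ contains half of each $I_n$ with $n\ge n_0$ and $a_n\ge1$,
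\begin{equation}\label{eq:T}
E[T_1]\ge c(K')\,E\sum_{n\ge n_0}g_n^{2\beta}\kappa_n(S_n)\1_{\{a_n\ge1,\ |S_n|\le Kb_n,\ \Gamma_n\le K'\}} .
\end{equation}

By \eqref{eq:telescope} and \eqref{eq:div}, $\sum_ng_n^{2\beta}\kappa_n(S_n)\ge cM$. So Lemma \ref{lem:lyapunov} gives, for large $M$,
\[
E\sum_{n\ge n_0}g_n^{2\beta}\kappa_n(S_n)\1_{\{|S_n|\le Kb_n\}}\ge3c_2M,
\]
with an absolute $c_2>0$. By Lemma \ref{lem:gamma}, we can fix $K'$ such that the terms with $\Gamma_n>K'$ contribute at most $c_2M$. Now fix $R'=R+10+2K+K'$. The terms with $a_n<1$ and $\Gamma_n\le K'$ then vanish on $\G_\infty^{R'}(0)$. By \eqref{eq:telescope} they contribute at most $C\eta M\le c_2M$, if $\eta$ is small. The expectation in \eqref{eq:T} is thus at least $c_2M$, and \eqref{eq:moments} is proved.
\end{proof}

\section{Tanaka's formula}\label{sec:tanaka}

We return to stochastic calculus. Assume that $V$ is locally absolutely continuous, and fix $T>0$ with $V(T)>0$. For $h$ in the linear span of $\{X_t;\ t\in[0,T]\}$, the function $\underline h(s)=E[X_sh]$ is then absolutely continuous. Hence \cite[Theorem 5.1]{Be} gives \eqref{eq:ito} for all $\varphi\in C^2(\R)$ with bounded first and second derivatives. The Wick--Skorokhod integral $J=\int_0^TZ_s\,d^\diamond X_s$ of that paper is a square-integrable random variable which satisfies $E[Je^h]=\int_0^TE[Z_se^h]\,d\underline h(s)$. Local times need not be square-integrable, so we use imaginary exponents.

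\begin{defi}
Let $Z$ be a bounded measurable process. An integrable functional $J$ of $(X_t)_{t\in[0,T]}$ is the \emph{$L^1$-Wick--Skorokhod integral} of $Z$ if, for all $h$ as above,
\[
E[Je^{\ii h}]=\ii\int_0^TE[Z_se^{\ii h}]\,d\underline h(s).
\]
\end{defi}

This determines $J$ uniquely. By analytic continuation, $J$ coincides with the integral of \cite{Be} whenever the latter exists.

\begin{thm}\label{thm:tanaka}
If $(\tau_n)$ is bounded or \eqref{eq:wiener} holds, then $\operatorname{sgn}(X-x)$ has an $L^1$-Wick--Skorokhod integral for almost every $x$, and
\[
|X_T-x|=|x|+\int_0^T\operatorname{sgn}(X_s-x)\,d^\diamond X_s+L_T(x).
\]
Here $L_T$ is the density of the signed measure $\mu^V(A)=\int_0^T\1_A(X_s)\,dV(s)$. In all other cases, the integral exists for almost no $x$.
\end{thm}
\begin{proof}
Let $p_v$ be the centered Gaussian density with variance $v$. We regard $P$ as the law of $X$ on the rational times in $[0,T]$. For $x\ne0$ we have $\sup_vp_v(x)\le1/|x|$, so
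\[
\Pi_x=\int_0^TP(\,\cdot\,|X_s=x)\,p_{V(s)}(x)\,dV(s)
\]
is a finite signed measure. Apply \eqref{eq:ito} to $\varphi=|\cdot-x|*p_\eps$, multiply by $e^{\ii h}$, take expectations and let $\eps\to0$. Dominated convergence gives
\[
E[(|X_T-x|-|x|)e^{\ii h}]=\ii\int_0^TE[\operatorname{sgn}(X_s-x)e^{\ii h}]\,d\underline h(s)+\int e^{\ii h}\,d\Pi_x .
\]
By uniqueness of Fourier transforms, the integral of $\operatorname{sgn}(X-x)$ exists if and only if $\Pi_x\ll P$. It then equals $|X_T-x|-|x|-d\Pi_x/dP$. Taking $h=0$ shows that $\Pi_x\neq0$.

By Fubini's theorem, $\Pi_x(d\omega)\,dx=P(d\omega)\,\mu^V_\omega(dx)$, and $\mu^V\ll\mu_{[0,T]}$. If $X$ has a local time, it follows that $\Pi_x=L_T(x)P$ for almost every $x$. If $X$ is singular, then $P\otimes\mu_{[0,T]}$ is carried by the set of $(\omega,x)$ at which $\mu_{[0,T]}$ has infinite density. This set is $P\otimes\mathrm{Leb}$-null, so $\Pi_x\perp P$ for almost every $x$. Theorem \ref{thm:main} completes the proof.
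\end{proof}

\section{Applying the test}\label{sec:ex}

The capacity is monotone and subadditive, and $\Cp(A)\le(1+\operatorname{diam}A)^{1/2}$. These facts yield two simple criteria. The first one covers both the differentiable case and \eqref{eq:berman}, because $V(t)\le Ct^2\tau_n$ on $I_n$.

\begin{cor}\label{cor:series}
(i) If $\sum_n\min(1,a_n^2)\,\tau_n^{-1/2}<\infty$, then $X$ has a local time.

(ii) If $\tau_n\to\infty$ and $a_n^2=O(\sqrt{\tau_n})$, then $X$ is singular.
\end{cor}
\begin{proof}
(i) We may assume $\tau_n\to\infty$. Working from left to right, we can cover $\T_j$ by at most $1+\sum_{\tau_n\in\T_j}\min(1,a_n^2)$ intervals of length one. Hence \eqref{eq:wiener} holds.

(ii) For large $j$, the set $\T_j$ contains $N\asymp2^{j/2}$ points at mutual distances at least $2^{j/2}$. The uniform distribution on them has energy at most $N^{-1}(1+C2^{-j/4}\sqrt N)$. So the terms of \eqref{eq:wiener} do not tend to zero.
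\end{proof}

\begin{exmp}[The size of $V$ does not decide]\label{ex:size}
Let $\alpha>0$, and define two spectral measures by
\[
F_1([0,x])=(\log_2(1+x))^\alpha,\qquad F_2=\sum_{k\ge1}3k^2\delta_{x_k},\quad\log_2x_k=k^{3/\alpha}.
\]
Both distribution functions are equivalent to $(\log_2x)^\alpha$ at infinity. By slow variation, both processes satisfy
\[
V(t)\sim t^2(\log_2(1/t))^\alpha\quad(t\downarrow0),\qquad\tau_n\sim n^\alpha .
\]
For $F_1$ we have $a_n^2\asymp n^{\alpha-1}$. By Corollary \ref{cor:series}, the process has a local time if $\alpha>2$ and is singular if $\alpha\le2$. For $F_2$,
\[
\sum_{n\ge1}\frac{\min(1,a_n^2)}{\sqrt{\tau_n}}\le C\sum_{k\ge1}\sum_{n\ge1}\frac{\min(1,k^24^{-|n-k^{3/\alpha}|})}{n^{\alpha/2}}\le C\sum_{k\ge1}\frac{\log(k+1)}{k^{3/2}}<\infty .
\]
So the second process has a local time for every $\alpha$. Both variance functions are $C^1$. For $\alpha\le2$, It\^o's formula therefore holds for both processes, while Tanaka's formula holds only for the second.
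\end{exmp}

\begin{exmp}[Independent sums]\label{ex:sum}
Let $X'$ have the spectral measure $F_2$ with $\alpha=3/2$. Let $X''$ be independent of $X'$, with spectral measure
\[
F_3=\sum_{n\ge1}\delta_{2^n}+\sum_{i\ge1}8^i\delta_{2^{4^i}} .
\]
For $X''$ and for $X'+X''$ we have $\tau_n\asymp8^i$ on the range $4^i\le n<4^{i+1}$. So each such range meets a bounded number of the sets $\T_j$.

For $X''$, the steps $a_n$ are bounded, except at $O(i)$ indices at the two ends of the range. The remaining $\tau_n$ lie in an interval of length $C4^i$. The range thus has capacity at most $C2^i$. Since $\sum_i2^i8^{-i/2}<\infty$, the process $X''$ has a local time. The series in Corollary \ref{cor:series}(i) diverges here, so it cannot replace \eqref{eq:wiener}.

For $X'+X''$ we have $a_n^2\ge c$ for all $n$, and $a_n^2\ge cn$ if $n$ is a square. Hence, within the range, $|\tau_m-\tau_n|\ge c|m-n|$ always, and $|\tau_m-\tau_n|\ge c2^i|m-n|$ if $|m-n|\ge2^{i+3}$. The uniform distribution has energy at most $C4^{-i}2^{i/2}=C8^{-i/2}$. So the series \eqref{eq:wiener} diverges. The sum is singular, although both summands have local times.
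\end{exmp}

\section{Comparison to the literature}\label{sec:lit}

We list the closest earlier results and the sources of the tools used above.
\begin{enumerate}
\item Berman \cite{Ber}, and Geman and Horowitz \cite[Sections 21--22]{GH80}: The Fourier method shows that \eqref{eq:berman} characterizes the existence of a local time in $L^2(P\otimes dx)$. It gives no information when the integral diverges. Examples \ref{ex:size} and \ref{ex:sum} provide nondifferentiable processes which have local times in that regime. Recent developments of the method, such as \cite{SSV}, also give sufficient conditions.
\item Geman and Horowitz \cite{GH73,GH80}: The differentiable case of Theorem \ref{thm:main} and the differentiation argument in Lemma \ref{lem:diff} are taken from there. The survey \cite{GH80} also develops Berman's principle that regular local times force large difference quotients. Condition (d) is an exact form of this principle for the existence problem.
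\item Lifshits \cite{Li}: Examples of stationary Gaussian processes without a local time go back to this work. Singular occupation measures are also known for functions of Zygmund class, see \cite{AP}. Theorem \ref{thm:main} identifies all singular processes and excludes mixed cases.
\item Coutin, Nualart and Tudor \cite{CNT}, Mocioalca and Viens \cite{MV}, Lei and Nualart \cite{LN}, and Lebovits \cite{Le}: These papers study Tanaka's formula or weighted local times for various classes of Gaussian processes, in $L^2$ or in spaces of generalized random variables. Theorem \ref{thm:tanaka} decides, for stationary increments, when the terms of the formula are integrable random variables.
\item Tools: The splitting of a Gaussian field into independent layers, and the truncation of second moments along scales, are familiar from multiplicative chaos \cite{Ka}. The integral in (d) is a conical energy. Its relation to averages over directions is known from projection theory, see \cite{CT}. Wiener tests for random walks are classical \cite{IM,BPP}, and the appendix follows the standard argument.
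\end{enumerate}

Our proof uses that $X$ is real-valued and has stationary increments. We make no claim about vector-valued or general nonstationary Gaussian processes.

\appendix
\section{Brownian motion along a sequence of times}

\begin{prop}\label{prop:bm}
Let $0<\tau_0<\tau_1<\cdots$ tend to infinity. If \eqref{eq:wiener} holds, then $|B_{\tau_n}|\to\infty$ almost surely. Otherwise, for every $\theta\in\R$, $\liminf_n|\theta+B_{\tau_n}|=0$ almost surely.
\end{prop}
\begin{proof}
The tail $\sigma$-field of $B$ is trivial, so $\liminf_n|\theta+B_{\tau_n}|$ is almost surely constant. The constant does not depend on $\theta$, because the laws of the sequences $(\theta+B_{\tau_n})_n$ are equivalent. If it is finite, then $(B_{\tau_n})$ has a finite limit point, and the infimum over rational $\theta$ shows that the constant is zero. It therefore suffices to prove that \eqref{eq:wiener} holds if and only if, almost surely, only finitely many of the events
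\[
A_j=\{|B_t|\le1\text{ for some }t\in\T_j\}
\]
occur. Write $\mathcal E(\nu)=\sum_{s,t}\nu(s)\nu(t)(1+|s-t|)^{-1/2}$. For $s\le t$ and $|y|\le1$ we have
\[
P(|B_t|\le1\,|\,B_s=y)\asymp(1+t-s)^{-1/2}.
\]

Let $\nu$ be a probability measure on $\T_j$. The variable $\sum_t\nu(t)\1_{\{|B_t|\le1\}}$ has mean at least $c2^{-j/2}$ and second moment at most $C2^{-j/2}\mathcal E(\nu)$. Hence $P(A_j)\ge c2^{-j/2}\Cp(\T_j)$.

For the upper bound, condition on the path up to time $2^{j-1}$. Let $\nu(s)$ be the conditional probability that $s$ is the first point of $\T_j$ with $|B_s|\le1$, and let $|\nu|$ be the total mass of $\nu$. For $t\in\T_j$, the conditional probability of $|B_t|\le1$ is at most $C2^{-j/2}$. The Markov property gives
\[
\sum_{s\le t}\nu(s)(1+t-s)^{-1/2}\le C2^{-j/2}.
\]
Summing against $\nu(t)$, we get $|\nu|^2/\Cp(\T_j)\le\mathcal E(\nu)\le C2^{-j/2}|\nu|$. So the conditional probability of $A_j$ is at most $C2^{-j/2}\Cp(\T_j)$.

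Thus $P(A_j)\asymp2^{-j/2}\Cp(\T_j)$, and $P(A_i\cap A_j)\le CP(A_i)P(A_j)$ for $j\ge i+2$. If the series converges, apply the Borel--Cantelli lemma. If it diverges, apply the Kochen--Stone lemma \cite{KS} along the even or the odd indices.
\end{proof}

\end{document}
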